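\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\prox}{\operatorname{prox}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\title{Multiplicity estimates without the $D$-property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
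We prove a multiplicity estimate of the optimal order for every formal
power series solution of a system of algebraic differential equations in
characteristic zero. The system may be nonlinear and arbitrarily
singular. This removes the $D$-property from Nesterenko's theorem.
The new ingredient is that proper invariant subvarieties stay at a
positive distance from the solution, which we deduce from Turrittin's
normal form of the variational equation.
\end{abstract}

\maketitle

\section{Introduction}\label{s_intro}

Let $k$ be a field of characteristic zero, and let
$f=(f_1,\dots,f_m)\in k[[z]]^m$ solve a system
\begin{equation}\label{e_system}
  A_0(z,f)\,f_i'=A_i(z,f)\qquad(1\le i\le m),
\end{equation}
where $A_i\in k[z,X_1,\dots,X_m]$ and $A_0(z,f)$ is a nonzero series.
A multiplicity estimate bounds the order of vanishing of a nonzero series
$P(z,f)$ in terms of the degrees of the polynomial~$P$. Such bounds
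provide the nonvanishing step in many proofs of algebraic independence.
Counting coefficients suggests the bound
\begin{equation}\label{e_expected}
  \ord P(z,f)\le C\,(\deg_zP+1)(\deg_XP+1)^m .
\end{equation}

For linear systems, estimates of this kind go back to Shidlovskii; see
Bertrand and Beukers~\cite{BB}. For nonlinear systems, Nesterenko
\cite{Nes96}, \cite[Chapter~10]{NP} proved \eqref{e_expected} under a
hypothesis called the \emph{$D$-property}. It asks for a constant $c$ such
that each nonzero prime ideal of $k[z,X]$ stable under
$A_0\partial_z+\sum_iA_i\partial_{X_i}$ contains a polynomial $E$ with
$\ord E(z,f)\le c$. For algebraically independent $f_i$, this is automatic
when $A_0(0,f(0))\ne0$; see also Gabrielov~\cite{Gab} for that case.
At a singular point it has to be checked separately. Nesterenko did so for
Ramanujan's functions by analyzing their stable ideals, as a step towards
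the algebraic independence of $\pi$ and $e^\pi$. The later treatments of
singular points by Zorin~\cite{Zor} and Binyamini~\cite{Bin} also assume
a condition on stable ideals; Zorin observed that a weaker, metric form
of it suffices.

We show that no such condition is needed. Let $V(h,d)\subset k[[z]]$ be the
vector space of the series $P(z,f)$ with $\deg_zP\le h$ and $\deg_XP\le d$.

\begin{theorem*}
For every solution $f\in k[[z]]^m$ of \eqref{e_system}, there is a constant
$C$ such that
\[
  \ord g\le C\dim_kV(h,d)
\]
holds for all $h,d\ge1$ and all nonzero $g\in V(h,d)$.
In particular, \eqref{e_expected} holds, with a suitable $C$, whenever
$P(z,f)\ne0$.
\end{theorem*}

The estimate is optimal up to the constant, since $V(h,d)$ contains a
nonzero series of order at least $\dim_kV(h,d)-1$. The series $f_i$ may
diverge and may be algebraically dependent. To our knowledge the result is
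new even for convergent, algebraically independent series, for which the
$D$-property can fail (Example~\ref{picard}). We give no explicit value
for~$C$. It cannot depend on the degrees of the system alone, as the
equation $zf'=Nf$ shows.

The new step is Theorem~\ref{far}: in the Zariski closure of $f$, no proper
invariant subvariety has a point very close to $f$ in the $z$-adic metric.
The elimination argument that turns this into a multiplicity estimate is
Nesterenko's \cite[Chapters~3 and~10]{NP}. We give it in full in
Sections~\ref{s_def}, \ref{s_escape} and~\ref{s_main}, since we need it
with a different hypothesis and on an arbitrary variety.

\subsection*{Convention}

Extending $k$ does not change the dimensions of the spaces $V(h,d)$, so we
take $k$ algebraically closed. We write $\Omega$ for the field of Puiseux
series over $k$, which is an algebraic closure of $k((z))$, and $\ord$ for
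its valuation. The valuation of a vector or of a polynomial is the minimum
over its coefficients. Subvarieties are closed and irreducible.
Constants depend only on $f$ and on the system.

\section{Basic definitions}\label{s_def}

Put $A=k[z,f_1,\dots,f_m]\subset k[[z]]$ and $q=A_0(z,f)$.
The derivation $D=q\,d/dz$ preserves $A$, and there is an integer $b\ge1$
such that
\begin{equation}\label{e_D}
  DV(h,d)\subset V(h+b,d+b),\qquad \ord Dg\ge\ord g-1 .
\end{equation}
We identify $f$ with the point $(1:f_1:\dots:f_m)$. Let
$Y\subset\PP^m_{k(z)}$ be its Zariski closure, let $r=\dim Y$, and let
$\mathcal Y$ be the closure of $Y$ in $\PP^1_k\times\PP^m_k$.
The affine part of $\mathcal Y$ is $\operatorname{Spec}A$.
Subvarieties of $Y$ not contained in the hyperplane at infinity correspond
to primes of $A$ meeting $k[z]$ in zero. We call such a subvariety
\emph{invariant} if its prime is stable under~$D$.

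The transcendence degree of $k(f)$ over $k$ is $r+\epsilon$ with
$\epsilon\in\{0,1\}$. We set
\[
  \Delta(h,d)=hd^r+\epsilon\,d^{r+1}.
\]
Counting monomials in transcendence bases, and expanding an intersection
product, gives a constant $C_1$ such that for $h,d\ge1$,
\begin{equation}\label{e_Delta}
  \Delta(h,d)\le C_1\dim_kV(h,d),\qquad
  \mathcal O(h,d)^{r+1}\cdot\mathcal Y\le C_1\Delta(h,d).
\end{equation}
For the second inequality, note that the image of $\mathcal Y$ in $\PP^m_k$
has dimension $r+\epsilon$.

\begin{definition}
Points $\beta\in\PP^m(\Omega)$ are given coordinates with $\ord\beta=0$.
We put
\[
  \rho(\beta)=\min_{1\le i\le m}\ord(\beta_i-f_i\beta_0),\qquad
  \rho(Z)=\sup_{\beta\in Z(\Omega)}\rho(\beta)
\]
for a subvariety $Z\subsetneq Y$.
\end{definition}

If $\rho(Z)>0$, then $Z$ corresponds to a nonzero prime $\fp\subset A$, and
\begin{equation}\label{e_rho}
  \ord g\ge\rho(Z)\qquad\text{for all }g\in\fp .
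\end{equation}
In particular $\rho(Z)$ is finite.

\begin{definition}
Let $Z$ be an effective cycle of dimension $s$ in $\PP^m_{k(z)}$. Its Chow
form $F_Z(u_0,\dots,u_s)$ is a polynomial in $s+1$ linear forms, which we
scale to have coprime coefficients in $k[z]$. Let $\Lambda$ be the
$k[[z]]$-module of linear forms over $k[[z]]$, and $\Lambda_f$ the direct
summand of those vanishing at~$f$. The \emph{height} and the
\emph{proximity} of $Z$ are
\[
  \hgt Z=\deg_zF_Z,\qquad
  \prox Z=\ord\bigl(F_Z|_{\Lambda_f^{s+1}}\bigr).
\]
Both are additive in $Z$, and both vanish for the empty cycle.
\end{definition}

\begin{lemma}\label{bezout}
Let $Z\subset Y$ be a subvariety of dimension $s$. Let
$Q\in k[z][X_0,\dots,X_m]$ be a form of degree $d\ge1$, with
$\deg_zQ\le h$, that does not vanish on $Z$. Put $H=d\hgt Z+h\deg Z$.
\begin{enumerate}
\item If $Z\ne Y$, then $\prox Z\le(s+1)\rho(Z)\deg Z$.
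\item We have $\hgt(Z\cdot Q)\le H$.
\item If $Z\ne Y$ and $\ord Q(f)\ge\rho(Z)-B$ with $B\ge0$, then
\[
  \prox Z\le\prox(Z\cdot Q)+H+B\deg Z .
\]
\item If $Z=Y$, then $\ord Q(f)\le\prox(Y\cdot Q)+H$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the product formulas for Chow forms. If linear forms
$\ell=(\ell_1,\dots,\ell_s)$ cut $Z$ in a zero-cycle $\sum\beta$, then
\[
  F_Z(u,\ell)=c\prod_\beta u(\beta),\qquad
  G(\ell)=c^d\prod_\beta Q(\beta),
\]
where $c$ depends on $\ell$, and where $G=aF_{Z\cdot Q}$ for a nonzero
$a\in k(z)$ that does not. When $s=0$, we read $F_{Z\cdot Q}=1$.
Since $k$ is infinite, the valuation of a polynomial on a free
$k[[z]]$-module is attained at any point whose reduction is general.

For (1), let $v_j$ be the valuation of $F_Z$ with $j$ arguments restricted
to $\Lambda_f$ and the others ranging over $\Lambda$. Then $v_0=0$ and
$v_{s+1}=\prox Z$. Suppose that $v_j$ is finite, and take general
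$\ell_1,\dots,\ell_j\in\Lambda_f$ and
$\ell_{j+1},\dots,\ell_s\in\Lambda$. The first formula gives
\begin{equation}\label{e_step}
  v_j=\ord c\ge0,\qquad v_{j+1}=\ord c+\sum_\beta\rho(\beta).
\end{equation}
So (1) follows by induction on $j$.

Now apply the two formulas to general integral forms at any place of
$k(z)$. They show that the Gauss norms at that place satisfy
$\|G\|\le\|F_Z\|^d\|Q\|^{\deg Z}$. Hence $a\in k[z]$ and
$\deg a+\hgt(Z\cdot Q)\le H$. This proves (2) and shows that $\ord a\le H$.

Finally take general $\ell\in\Lambda_f^s$. These forms cut $Z$ in a
zero-cycle, because the base locus of $\Lambda_f$ is a point. We get
\[
  \prox(Z\cdot Q)+H\ge\ord G(\ell)\ge\ord c+\sum_\beta\ord Q(\beta),
\]
and all terms on the right are nonnegative. In case (4), one of the points
$\beta$ is $f$. In case (3), we have
$\ord Q(\beta)\ge\min\{\ord Q(f),\rho(\beta)\}\ge\rho(\beta)-B$, and we
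conclude by \eqref{e_step} with $j=s$.
\end{proof}

\section{Invariant subvarieties}\label{s_invariant}

The $D$-property asks for a uniform bound on the smallest order of an
element of an invariant prime. In this section we bound the smaller
quantity on the right of \eqref{e_rho}.

\begin{theorem}\label{far}
There is a constant $\rho_0$ such that $\rho(Z)\le\rho_0$ holds for every
invariant subvariety $Z\subsetneq Y$.
\end{theorem}

We use the following normal form; see \cite{Tur} and
\cite[Chapter~3]{vdPS}.

\begin{theorem}[Hukuhara--Turrittin--Levelt]\label{turrittin}
Every linear system $zy'=My$ over $k((z))$ is equivalent, by a linear change
of unknowns over some $k((z^{1/e}))$, to a system with matrix
\[
  J+\sum_{j=1}^lz^{-c_j}E_j .
\]
Here $l\ge0$, the numbers $c_1>\dots>c_l>0$ lie in $e^{-1}\ZZ$, the $E_j$ are
diagonal matrices over $k$, and $J$ is a matrix over $k$ commuting with
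every $E_j$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{far}]
We may assume that $r\ge1$.

\emph{Step 1: coordinates near $f$.}
The derivations $d/dz$ on the two factors induce a derivation of
$A[1/q]\otimes_{k[z]}k((z))$. Let $\theta$ be $z$ times this derivation.
Evaluation at $f$ is the multiplication map to $k((z))$. It commutes with
the derivations, so its kernel is stable under~$\theta$.

The point $f$ lies over the generic point of $Y$, so it is a smooth point of
$Y_{k((z))}$. Choose local parameters $y=(y_1,\dots,y_r)$ there. They
identify an analytic neighborhood of $f$, on which $q$ is invertible, with a
polydisc $\ord y\ge m_0$. This polydisc contains every $\beta\in Y(\Omega)$
with $\rho(\beta)$ large enough, and on it $\rho(\beta)-\ord y(\beta)$ is
bounded. The derivation extends to analytic functions on the polydisc as
$z\partial_z+\sum_i\theta(y_i)\partial_{y_i}$, and each $\theta(y_i)$
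vanishes at the origin. By Theorem~\ref{turrittin}, after a linear change of
parameters over $k((z^{1/e}))$ and an increase of $m_0$, we have
\[
  \theta y=\Bigl(J+\sum_{j=1}^lz^{-c_j}E_j\Bigr)y+O(y^2).
\]
None of these choices depends on a subvariety. Put $c_{l+1}=0$.

\emph{Step 2: rescaling.}
Let $Z\subsetneq Y$ be an invariant subvariety meeting the polydisc. Since
$f\notin Z$, the maximum principle shows that $\ord y$ attains a maximum
$\sigma\in\QQ$ on the points of $Z$ in the polydisc. We will reach a
contradiction if $\sigma$ exceeds a bound independent of~$Z$.

Choose a multiple $N$ of $e$ with $N\sigma\in\ZZ$, and put $y=z^\sigma w$.
Let $R$ be the $z$-adic completion of $k[[z^{1/N}]][w]$. The equations of
$Z$ generate a $\theta$-stable ideal of $R[1/z]$. Let $I$ be its
intersection with $R$, and $\bar I$ the image of $I$ in $k[w]$.
The ring $R/I$ has no $z$-torsion, so the zeros of $\bar I$ are exactly the
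reductions of the points of $Z$ with $\ord w\ge0$. By the choice of
$\sigma$, this set is nonempty and does not contain the origin. Thus
\begin{equation}\label{e_bar}
  1\notin\bar I,\quad\text{and some element of $\bar I$ has constant term $1$.}
\end{equation}

For a constant matrix $E$, write
$\partial_E=\sum_i(Ew)_i\partial_{w_i}$. In the coordinates $(z,w)$, the
linear part of $\theta$ is
\[
  \theta_1=z\partial_z+\partial_{J-\sigma}
           +\sum_{j=1}^lz^{-c_j}\partial_{E_j}.
\]
The remaining terms of $\theta y$ are at least quadratic. Hence
$(\theta-\theta_1)R\subset z^{\sigma-m_1}R$ for an integer $m_1$ independent
of $Z$. Put $M_j=\sigma-m_1-jc_1$, and assume that $\sigma$ is so large that
$M_{l+1}>0$.

\emph{Step 3: removing the irregular part.}
Every monomial in $w$ is an eigenvector of each $\partial_{E_j}$. Let
$R_j\subset R$ be the closed span over $k[[z^{1/N}]]$ of the monomials
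killed by $\partial_{E_1},\dots,\partial_{E_j}$, and let
$\pi_j\colon R\to R_j$ discard the other monomials. Since $J$ commutes with
the $E_j$, the operator $\theta_1$ commutes with the $\partial_{E_j}$.
Therefore $T_j=z^{c_{j+1}}\theta_1$ preserves $z^aR_j$ for $0\le j\le l$
and all $a\in N^{-1}\ZZ$. Put
\[
  N_j=\pi_jI+z^{M_{j+1}}R_j .
\]
We prove by induction on $0\le j\le l$ that
\begin{equation}\label{e_induction}
  \pi_jI\subset I+z^{M_j}R\qquad\text{and}\qquad T_jN_j\subset N_j .
\end{equation}

The first inclusion is trivial for $j=0$. Assume it for some $j$. Given
$g\in I$, write $\pi_jg=g_1+z^{M_j}g_2$ with $g_1\in I$ and $g_2\in R$. Then
\[
  \theta_1\pi_jg
  =\theta g_1-(\theta-\theta_1)g_1+\theta_1(z^{M_j}g_2)
  \in I[1/z]+z^{M_{j+1}}R .
\]
Since $T_j\pi_jg\in R$ and $I[1/z]\cap R=I$, we obtain
$T_j\pi_jg\in I+z^{M_{j+1}}R$. This element is fixed by $\pi_j$, so it lies
in $N_j$. This proves the second inclusion for $j$.

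Now let $j<l$. The $k$-vector space $R_j/z^{M_{j+1}}R_j$ is a union of
finite-dimensional $T_j$-stable subspaces, because $T_j$ preserves the degree
in $w$. On this space $T_j-\partial_{E_{j+1}}$ raises the $z$-adic order, so
it is nilpotent. It also commutes with the diagonalizable operator
$\partial_{E_{j+1}}$. Hence $\pi_{j+1}$ is the projection onto the generalized
kernel of $T_j$ along the other generalized eigenspaces, and it preserves
every $T_j$-stable subspace. We conclude that
\[
  \pi_{j+1}I\subset\pi_{j+1}N_j\subset N_j\subset I+z^{M_{j+1}}R ,
\]
which completes the induction.

\emph{Step 4: the regular part.}
Let $\bar N$ be the image of $N_l$ in $k[w]$. By \eqref{e_induction}, it is
contained in $\bar I$ and stable under the reduction of $T_l$, which is
$\partial_{J-\sigma}$. By \eqref{e_bar}, it contains a polynomial with
constant term~$1$.

Let $\lambda_1,\dots,\lambda_r$ be the eigenvalues of $J$. On forms of degree
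$n$, the eigenvalues of $\partial_{J-\sigma}$ are the sums
$\sum_ia_i(\lambda_i-\sigma)$ with integers $a_i\ge0$ adding up to $n$. Fix a
$\QQ$-linear map $\tau\colon k\to\QQ$ with $\tau(1)=1$. If
$\sigma>\max_i\tau(\lambda_i)$, none of these sums vanishes for $n>0$.
The generalized kernel of $\partial_{J-\sigma}$ then consists of the
constants, and projecting onto it gives $1\in\bar N\subset\bar I$.
This contradicts \eqref{e_bar}.
\end{proof}

The next example, which is not used in the proof, shows that
Theorem~\ref{far} cannot be improved to the $D$-property.

\begin{example}\label{picard}
Let $k=\CC$, and let $\omega_1(t),\omega_2(t)$ be a basis of periods of the
Legendre family near a point $t_0\ne0,1$. Let $x_{a,b}(t)$ be the abscissa of
the point with elliptic logarithm $a\omega_1+b\omega_2$. These functions are
Picard's solutions of one sixth Painlev\'e equation; see \cite{Maz}.
They are algebraic for rational $(a,b)$, and monodromy acts on $(a,b)$
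through $\Gamma(2)$, up to sign. With $z=t-t_0$, the pairs
$f_{a,b}=(zx_{a,b},zx'_{a,b})$ solve a single system of the form
\eqref{e_system}.

The meromorphic map $\Psi(a,b)=(x_{a,b}(t_0),x'_{a,b}(t_0))$ has generic rank
two, since the Wronskian of the periods is nonzero. So no nonzero polynomial
vanishes on $\Psi(\RR^2\setminus\ZZ^2)$. If $E(z,f_{a,b})=0$, then the lowest
homogeneous part $G$ of $E$ satisfies $G(1,\Psi(a,b))=0$.

Take $f=f_{a,b}$ with $a,b$ real and $1,a,b$ linearly independent over $\QQ$.
The monodromy orbit of $(a,b)$ is dense in $\RR^2/\ZZ^2$, so the components
of $f$ are algebraically independent over $\CC(z)$. For an odd prime $p$,
let $\fp_p$ be the ideal of relations satisfied by $(z,f_{1/p,0})$. It is a
nonzero stable prime. By monodromy, its elements vanish on $(z,f_{a',b'})$
for every nonzero $p$-torsion point $(a',b')$ of $\RR^2/\ZZ^2$.

Suppose that each $\fp_p$ contains an $E_p$ with $\ord E_p(z,f)\le c$. As
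$f(0)=0$, the lowest homogeneous part $G_p$ of $E_p$ has degree at most $c$.
After scaling, a subsequence of the polynomials $G_p(1,\cdot,\cdot)$ converges
to a nonzero polynomial. This limit vanishes on $\Psi(\RR^2\setminus\ZZ^2)$,
which is impossible. Hence $f$ does not have the $D$-property.
\end{example}

\section{Differentiation}\label{s_escape}

A subvariety close to $f$ lies in no proper invariant subvariety. Following
Nesterenko, we deduce that an equation of nearly minimal degree leaves its
ideal after a bounded number of differentiations.

\begin{lemma}\label{length}
Let $\fq\subset A$ be a prime that is not stable under $D$ and is minimal
over an ideal $I$. If $D^jI\subset\fq$ for $0\le j\le T$, then
$A_\fq/IA_\fq$ has length at least $T$.
\end{lemma}

\begin{proof}
Let $\kappa$ be the residue field of $\fq$. The formula
$g\mapsto\sum_j(D^jg\bmod\fq)\,t^j/j!$ defines a ring homomorphism
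$A_\fq\to\kappa[[t]]$ that sends $I$ into $(t^{T+1})$. Choose $g\in\fq$ with
$Dg\notin\fq$. Its image has order one, so the ideals $(I,g^j)A_\fq$ for
$0\le j\le T$ form a strictly decreasing chain.
\end{proof}

\begin{proposition}\label{escape}
There are constants $B\ge1$ and $\rho_1\ge0$ with the following property.
Let $h,d\ge B$, and let $Z\subsetneq Y$ be a subvariety with
$\rho(Z)>\rho_1$ on which a nonzero element of $V(h,d)$ vanishes. Then some
$g\in V(2h,2d)$ does not vanish on $Z$ and satisfies $\ord g\ge\rho(Z)-B$.
\end{proposition}

\begin{proof}
Fix an integer $T>(r+1)4^rC_1^2$ and put $B=b(r+1)T$. Choose a nonzero
$g_*\in A$ such that $A[1/g_*]$ is regular. Take
$\rho_1\ge\max\{\rho_0,\ord g_*\}$ that also bounds the orders of the nonzero
elements of the finite-dimensional space $V(B,B)$. Let $\fp$ be the prime of
$Z$. By \eqref{e_rho}, the ring $A_\fp$ is regular and $\fp\cap V(B,B)=0$.
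By Theorem~\ref{far}, no nonzero prime contained in $\fp$ is stable under
$D$, since it defines a proper subvariety containing~$Z$.

Starting from $(h,d)$, repeatedly replace each entry $n$ by
$\max\{B,\lceil n/2\rceil\}$ until $(B,B)$ is reached. Let $(\mu,\nu)$ be the
last pair for which $\fp\cap V(\mu,\nu)$ contains a nonzero element $g_0$.
With $\mu'=\lceil\mu/2\rceil$ and $\nu'=\lceil\nu/2\rceil$, we have
\begin{equation}\label{e_minimal}
  \fp\cap V(\mu',\nu')=0 .
\end{equation}
For $j\le rT$, the element $D^jg_0$ lies in $V(2\mu,2\nu)$ and has order at
least $\rho(Z)-B$, by \eqref{e_D} and \eqref{e_rho}. So it suffices to show
that one of these elements is not in $\fp$.

Suppose that all of them are. For $0\le a\le r$, let $I_a$ be the ideal
generated by the $D^jg_0$ with $j\le aT$. The heights of the $r+1$ ideals
$I_aA_\fp$ are nondecreasing and lie between $1$ and $r$, so two consecutive
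ones agree. Hence some prime $\fq\subset\fp$ contains $I_{a+1}$ and is minimal
over $I_a$. By Lemma~\ref{length}, the length of $A_\fq/I_aA_\fq$ is at
least~$T$.

Let $\mathcal W\subset\mathcal Y$ be the subvariety defined by $\fq$, let
$n\le r$ be its codimension, and put $L=\mathcal O(\mu',\nu')$. The generators
of $I_a$ give sections of $L^4$, and $\mathcal W$ is a component of their base
locus. Cut $\mathcal Y$ successively by $n$ general linear combinations of
these sections, discarding before each cut the components lying in the base
locus. No discarded component contains $\mathcal W$. As $A_\fq$ is regular,
$\mathcal W$ occurs in the resulting cycle with multiplicity at least the
length above. B\'ezout's theorem and \eqref{e_Delta} give
\[
  T\deg_L\mathcal W\le4^r\deg_L\mathcal Y\le4^rC_1\Delta(\mu',\nu').
\]
On the other hand, a projective variety of degree $\delta$ and dimension $s$
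spans a linear space of dimension at most $\delta+s-1$; see \cite{EH}.
By \eqref{e_minimal}, the space $V(\mu',\nu')$ injects into $A/\fq$. Therefore
\[
  C_1^{-1}\Delta(\mu',\nu')\le\dim_kV(\mu',\nu')
  \le\deg_L\mathcal W+r\le(r+1)\deg_L\mathcal W .
\]
The two displays contradict the choice of $T$.
\end{proof}

\section{Proof of Main Theorem}\label{s_main}

Fix $h,d\ge B$. For an effective cycle $Z$ of dimension $s$, put
\[
  \delta(Z)=d^{s+1}\hgt Z+hd^s\deg Z .
\]
This is additive in $Z$, and we let it be zero for the empty cycle.

\begin{proposition}\label{cycles}
There are constants $K_0,\dots,K_{r-1}$, independent of $h$ and $d$, such
that $\prox Z\le K_s\delta(Z)$ holds for every subvariety $Z\subsetneq Y$ of
dimension $s$ that lies at infinity or on which a nonzero element of $V(h,d)$
vanishes.
\end{proposition}

\begin{proof}
Put $K_{-1}=0$ and argue by induction on $s$. If $\rho(Z)\le\rho_1$, which
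includes the case where $Z$ lies at infinity, Lemma~\ref{bezout}(1) gives
$\prox Z\le(s+1)\rho_1\delta(Z)$.

Otherwise take $g$ from Proposition~\ref{escape}, and write $g=Q(f)$ with $Q$
a form of degree $2d$ and $\deg_zQ\le2h$. Lemma~\ref{bezout}(2) and B\'ezout's
theorem give $\delta(Z\cdot Q)\le4\delta(Z)$. The induction hypothesis applies
to the components of $Z\cdot Q$. So Lemma~\ref{bezout}(3) yields
\[
  \prox Z\le4K_{s-1}\delta(Z)+2d\hgt Z+(2h+B)\deg Z
         \le(4K_{s-1}+3)\delta(Z).
\]
Thus $K_s=\max\{(s+1)\rho_1,\,4K_{s-1}+3\}$ works.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By \eqref{e_Delta}, it is enough to bound $\ord g$ by a constant multiple of
$\Delta(h,d)$. Replacing $(h,d)$ by $(Bh,Bd)$ multiplies $\Delta$ by a
constant, so we may assume that $h,d\ge B$.

Write $g=P(f)$ with $P$ a form of degree $d$ and $\deg_zP\le h$. Since
$g\ne0$, this form does not vanish on $Y$. Lemma~\ref{bezout}(2) gives
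$\delta(Y\cdot P)\le2\delta(Y)$. By Lemma~\ref{bezout}(4) and
Proposition~\ref{cycles},
\[
  \ord g\le\prox(Y\cdot P)+d\hgt Y+h\deg Y\le(2K_{r-1}+1)\,\delta(Y).
\]
If $\epsilon=0$, then $z$ is transcendental over $k(f)$, so $Y$ is defined over
$k$ and $\hgt Y=0$. Hence in both cases
$\delta(Y)\le(\hgt Y+\deg Y)\Delta(h,d)$, which proves the first assertion.
The second follows from $\dim_kV(h,d)\le(h+1)(d+1)^m$.
\end{proof}

We end with the geometric form of the result, which applies to every formal
separatrix at a singular point of a polynomial vector field.

\begin{corollary}
Let $\xi$ be a polynomial vector field on $k^m$. Let $\gamma\in k[[z]]^m$ be a
nonconstant formal arc that is tangent to $\xi$ and not contained in its zero
set, and let $n$ be the dimension of the Zariski closure of $\gamma$. Then
there is a constant $C$ such that every polynomial $P$ of degree at most
$d$, where $d\ge1$, satisfies either $P(\gamma)=0$ or $\ord P(\gamma)\le Cd^n$.
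\end{corollary}

\begin{proof}
After permuting the coordinates and changing the formal parameter, we may
assume that $\gamma_1=\gamma_1(0)+z^e$ with $e\ge1$. Tangency gives
$\xi_1(\gamma)\gamma_i'=ez^{e-1}\xi_i(\gamma)$, and $\xi_1(\gamma)\ne0$ because
$\xi(\gamma)\ne0$. So $\gamma$ solves a system of the form \eqref{e_system}.
The dimension of $V(1,d)$ is at most twice the Hilbert function of the Zariski
closure of $\gamma$, which is $O(d^n)$. Main Theorem now applies.
\end{proof}

\end{document}
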